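\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\PP}{\mathbb P}
\newcommand{\KK}{\mathbb K}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}

\title[Greatest Common Divisors along Orbits]{Greatest Common Divisors along Orbits over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Vojta's conjecture predicts that two independent orbits of rational maps have a small greatest common divisor. We prove this unconditionally over function fields of curves in characteristic zero. If $f,g$ have degree $d\geq 2$, the points $(f^n(a),g^n(b))$ are Zariski dense and $\alpha,\beta$ are not both exceptional, then $f^n(a)-\alpha$ and $g^n(b)-\beta$ have $o(d^n)$ common zeros, counted with multiplicity. For a polarized endomorphism in any dimension, we obtain the analogous bound for the number of places where a dense orbit meets a subvariety of codimension at least two, outside a set of indices of density zero. The proofs use an auxiliary differential polynomial on the Kolchin closure of the orbit. For two rational maps, we remove the exceptional indices by proving a dynamical Mordell--Lang theorem for differential equations.
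\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Bugeaud, Corvaja and Zannier \cite{BCZ} proved that $\log\gcd(a^n-1,b^n-1)=o(n)$ for multiplicatively independent integers $a,b\geq 2$. Silverman \cite{Si05} interpreted this estimate as a case of Vojta's conjecture for a blown-up surface. The dynamical version of the problem replaces the powers by the orbits of two rational maps. Over number fields, Huang \cite{Huang} obtained the expected bound assuming Vojta's conjecture, and Matsuzawa \cite{Ma1} extended this conditional result to higher dimension.

In this paper we solve the problem over the function field $K=k(B)$ of a smooth projective curve $B$, where $k$ is algebraically closed of characteristic zero. As far as we know, the previous results in this setting concern three classes of maps. For maps coming from algebraic groups, there are the theorems of Ailon and Rudnick \cite{AR} and of Corvaja and Zannier \cite{CZ} on tori, and those of \cite{GHT,Gao} on elliptic curves and abelian varieties. For maps with constant coefficients, common zeros of iterates were studied by Hsia and Tucker \cite{HT}, whose question was answered in \cite{NZ,YZ}. For families of polynomials, one can combine equidistribution of small points with the classification of pairs having infinitely many common preperiodic parameters (see \cite{BDGHT,FG}). When equidistribution applies, it gives the stronger conclusion that the common zeros lie in a finite set. Our argument needs no such classification and treats all rational maps.

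Given $z,\alpha\in\PP^1(K)$ and $v\in B$, let $i_v(z,\alpha)$ be the intersection multiplicity over $v$ of their graphs in $B\times\PP^1$. It equals $\ord_v(z-\alpha)$ when both are regular at $v$. Recall that $\alpha$ is {\em exceptional} for $f$ if its backward orbit is finite; there are at most two such points. Our main result is the following.

\begin{theorem}\label{th:gcd}
Let $f,g\in K(z)$ have degree $d\geq 2$ and take $a,b,\alpha,\beta\in\PP^1(K)$. Assume that the points $(f^n(a),g^n(b))$, $n\geq 0$, are Zariski dense in $\PP^1\times\PP^1$, and that $\alpha$ is not exceptional for $f$ or $\beta$ is not exceptional for $g$. Then
$$
\lim_{n\to\infty}\frac{1}{d^n}\sum_{v\in B}\min\{i_v(f^n(a),\alpha),\,i_v(g^n(b),\beta)\}=0.
$$
\end{theorem}

In particular, if $f,g\in\CC[t][z]$ and $a,b,\alpha,\beta\in\CC[t]$ satisfy the hypotheses, the polynomial $\gcd(f^n(a)-\alpha,g^n(b)-\beta)$ has degree $o(d^n)$. Neither hypothesis can be omitted, see Example~\ref{ex:sharp}.

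Part of the proof works in any dimension. An endomorphism $f$ of a projective variety $X$ over $K$ is {\em polarized of weight} $q\geq2$ if $f^*L\simeq L^{q}$ for an ample line bundle $L$. For a closed subset $Y\subset X$ and $x\in X(K)$, let $r_Y(x)$ be the number of places at which $x$ reduces into $Y$.

\begin{theorem}\label{th:polarized}
Let $f$ be a polarized endomorphism of weight $q$ of a projective variety $X$ over $K$. Let $x\in X(K)$ have Zariski dense orbit and let $Y\subset X$ be closed of codimension at least two. For any $\varepsilon>0$, the set
$$
\{n\geq 0;\; r_Y(f^n(x))>\varepsilon q^n\}
$$
has Banach density zero. This set is finite if $X$ is smooth and $Y$ is a finite set of preperiodic points such that $f$ is \'etale along their cycles.
\end{theorem}

The trivial estimate is $r_Y(f^n(x))=O(q^n)$. One may try to improve it by observing that $f^{n-j}(x)$ meets $f^{-j}(Y)$ at the same places. This succeeds when the dynamical degrees satisfy a strict inequality \cite{Ma2}. For a polarized map it gains nothing, since the height is divided by $q^j$ and the degree of the equations is multiplied by $q^j$. We get the missing factor from a differential polynomial that vanishes to high order at all those places, as in Stepanov's method \cite{Stepanov}. The combination of jets and pull-backs was used by Yamanoi \cite{Yamanoi} for holomorphic curves in abelian varieties, where the group structure controls the jets. In our case, we construct the auxiliary polynomial modulo the differential equations of the orbit, whatever they are.

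The exceptional indices in Theorem~\ref{th:polarized} come from the points of the orbit where the auxiliary polynomial vanishes. For two rational maps, we prove in Section~\ref{sec:ML} that there are only finitely many of them. The multiplicities are controlled by a Roth-type estimate, proved in the Appendix. For a general pair $(X,Y)$, we do not know whether the set in Theorem~\ref{th:polarized} is always finite. Since the proofs use the derivation of $K$, they do not apply to number fields.

\section{Heights and Differential Equations}
Varieties are assumed to be geometrically integral. A {\em progression} is an infinite arithmetic progression in $\ZZ_{\geq0}$.

\subsection{Heights and Contacts}
The height of $z=(z_0:\cdots:z_M)\in\PP^M(K)$ is
$$
h(z)=-\sum_{v\in B}\min_i\ord_v z_i.
$$
For $P\in K^N$ we put $h(P)=h(1:P)$. Thus an element $\varphi\in K^*$ has $h(\varphi)$ poles and $h(\varphi)$ zeros. For $z\neq\alpha$ in $\PP^1(K)$ we have
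$$
i_v(z,\alpha)=\ord_v(z_0\alpha_1-z_1\alpha_0)-\min_i\ord_vz_i-\min_i\ord_v\alpha_i\geq0,
$$
and hence
\begin{equation}\label{eq:fmt}
\sum_v i_v(z,\alpha)=h(z)+h(\alpha).
\end{equation}
If $f^*L\simeq L^q$ and $h$ is a height attached to $L$, then $h(f(x))=qh(x)+O(1)$. The {\em canonical height} $\hat h_f(x)\geq 0$ is determined by
\begin{equation}\label{eq:canonical}
h(f^n(x))=\hat h_f(x)\,q^n+O(1).
\end{equation}

To define $r_Y(x)$, we fix a projective model of $X$ over $B$ and count the points $v\in B$ where the section given by $x$ meets the closure of $Y$. Two models agree over a dense open subset of $B$, so $r_Y$ is well defined up to a bounded function. In Theorems~\ref{th:gcd} and~\ref{th:polarized} we are free to replace $K$ by a finite extension.

\subsection{The Kolchin Topology}
Take $t\in K\setminus k$ and put $D=d/dt$. We denote by $K\{X_1,\ldots,X_N\}$ the ring of polynomials over $K$ in the variables $X_i^{(j)}$, $j\geq0$. The derivation $D$ extends to this ring, and $(DQ)(P)=D(Q(P))$ for $P\in K^N$.

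A subset of $X(K)$ is {\em Kolchin closed} if, in each affine chart, it is the zero set of a family of differential polynomials. This topology does not depend on $t$, and morphisms are continuous for it. It is Noetherian, by the Ritt--Raudenbush basis theorem \cite{Kolchin}.

Consider an endomorphism $f$ of $X$ and an orbit $x_n=f^n(x)$ in $X(K)$. The {\em return set} of a Kolchin closed set $Z$ is $\{n;\;x_n\in Z\}$.

\begin{defn}
The orbit has the {\em differential Mordell--Lang property} if every infinite return set contains a progression. In this case, we call a subset of $\ZZ_{\geq0}$ {\em negligible} if it is finite. Otherwise, we call it {\em negligible} if it has Banach density zero.
\end{defn}

Bell, Ghioca and Tucker \cite{BGT} proved that, for a continuous self-map of a Noetherian space, the return set of an orbit to a closed set is the union of finitely many progressions and a set of Banach density zero. Hence, in both cases, a return set containing no progression is negligible.

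\begin{lemma}\label{lem:classes}
There are finitely many progressions $\mathcal P_0,\ldots,\mathcal P_{m-1}$, covering all large integers, with the following property. For every Kolchin closed set $Z$ and every $i$, the set $\{n\in\mathcal P_i;\;x_n\in Z\}$ is either $\mathcal P_i$ or negligible.
\end{lemma}
\begin{proof}
For a progression $\mathcal P$, let $Z(\mathcal P)$ be the Kolchin closure of $\{x_n;\;n\in\mathcal P\}$. Choose $\mathcal P$ with $Z(\mathcal P)$ minimal, let $m$ be its difference, and put $\mathcal P_i=\mathcal P+i$. For any progression $\mathcal P'\subset\mathcal P$ we have $Z(\mathcal P')=Z(\mathcal P)$. Since $Z(\mathcal P'+i)$ is the closure of $f^i(Z(\mathcal P'))$, we also have $Z(\mathcal P'+i)=Z(\mathcal P_i)$. So, if the set in the statement contains a progression, it is $\mathcal P_i$. If it does not, it is negligible, by the preceding remark applied to $f^m$. Note here that the differential Mordell--Lang property passes to the orbits of $f^m$, as follows. If $Z$ has infinitely many returns in $\mathcal P_i$, choose a minimal closed subset $Z'\subset Z$ with this property. It is irreducible and is the closure of any infinite set of these returns. It contains $Z(\mathcal P_l)$ for some $l$, because its return set contains a progression. Thus $Z(\mathcal P_l)\subset Z'\subset Z(\mathcal P_i)$. Taking closures of images under $f$ permutes the sets $Z(\mathcal P_0),\ldots,Z(\mathcal P_{m-1})$ cyclically and preserves inclusions, so there is no strict inclusion among them. Hence $Z'=Z(\mathcal P_i)$, and every $n\in\mathcal P_i$ is a return.
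\end{proof}

\section{Common Zeros on a Differential Variety}
In this section we fix $N\geq2$ and put $R=K[X_1,\ldots,X_N]$. If $F_1,F_2\in R$ have degree at most $\delta$, the trivial bound for the number of common zeros of $F_1(P)$ and $F_2(P)$ is $\delta h(P)+O(1)$. We improve it for large $\delta$.

\begin{proposition}\label{prop:key}
Let $\fp\subset K\{X_1,\ldots,X_N\}$ be a prime ideal with $\fp\cap R=0$ and take $\varepsilon>0$. There is a constant $C=C(\fp,\varepsilon)$ with the following property. For any nonzero coprime $F_1,F_2\in R$ of degree at most $\delta$, there are a differential polynomial $Q_0\notin\fp$ and a constant $C'$ such that
$$
\#\{v\in B;\;\ord_vF_1(P)>0,\ \ord_vF_2(P)>0\}\leq(\varepsilon\delta+C)\,h(P)+C'
$$
for every zero $P\in K^N$ of $\fp$ with $Q_0(P)\neq0$.
\end{proposition}

The essential point is that $C$ does not depend on $F_1,F_2$. We fix an integer $\nu\geq1$ with $2^NN/\sqrt\nu\leq\varepsilon$ and divide the proof into three steps.

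\subsection{Choice of the Weight}
Give weight $j$ to $X_i^{(j)}$. Let $\mathcal M_w$ be the set of monomials of weight at most $w$ in the variables $X_i^{(j)}$ with $j\geq1$, including the monomial $1$. The series
$$
\sum_{w\geq0}(\#\mathcal M_w)\,u^w=(1-u)^{-1}\prod_{j\geq1}(1-u^j)^{-N}
$$
converges for $|u|<1$, so $\#\mathcal M_w$ grows subexponentially. Let $\rho(w)$ be the rank of the $R$-module generated by $\mathcal M_w$ modulo $\fp$. Since $1\leq\rho(w)\leq\#\mathcal M_w$, there is $w$ such that
\begin{equation}\label{eq:folner}
\rho(w+\nu)\leq2\rho(w).
\end{equation}
Put $\rho=\rho(w)$ and $\rho'=\rho(w+\nu)$. Choose $m_1,\ldots,m_{\rho'}\in\mathcal M_{w+\nu}$ that are $R$-linearly independent modulo $\fp$, the first $\rho$ of them in $\mathcal M_w$.

Let $E$ be the free $R$-module with basis $\mathcal M_{w+\nu}$. There are a nonzero $G\in R$ and $R$-linear maps $\ell_i:E\to R$ such that
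\begin{equation}\label{eq:reduction}
G\,Q\equiv\sum_{i=1}^{\rho'}\ell_i(Q)\,m_i\pmod\fp,\qquad Q\in E.
\end{equation}
Let $c$ bound the degrees of $G$ and of the $\ell_i(m)$, $m\in\mathcal M_{w+\nu}$. All these data depend only on $\fp$ and $\varepsilon$.

\subsection{The Auxiliary Polynomial}
Consider the ideal $I=(F_1,F_2)\subset R$ and put
$$
s=\lceil2^NN\sqrt\nu\,\delta\rceil+c,\qquad
V=\Big\{\sum_{i=1}^\rho A_im_i;\;A_i\in R,\ \deg A_i\leq s\Big\}.
$$
We have $V\cap\fp=0$ and $\dim_KV=\rho\binom{s+N}{N}$. If $Q\in V$ and $j\leq\nu$, then $D^jQ$ belongs to $E$ and its coefficients have degree at most $s$.

\begin{lemma}\label{lem:aux}
There is a nonzero $Q\in V$ such that $\ell_i(D^jQ)\in I$ for all $1\leq i\leq\rho'$ and $0\leq j<\nu$.
\end{lemma}
\begin{proof}
The homogenizations of $F_1,F_2$ are coprime, so they form a regular sequence. If $\delta_1,\delta_2$ are their degrees, the Hilbert series of the quotient is
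$$
\frac{1-u^{\delta_1}}{1-u}\cdot\frac{1-u^{\delta_2}}{1-u}\cdot\frac1{(1-u)^{N-1}}.
$$
Let $W\subset R/I$ be the image of the polynomials of degree at most $s+c$. As $c\leq s$, we obtain
$$
\dim_KW\leq\delta^2\binom{2s+N-2}{N-2}\leq2^{N-2}\delta^2\binom{s+N-2}{N-2}.
$$
Let $V_j$ be the set of $Q\in V$ with $\ell_i(D^lQ)\in I$ for all $i$ and all $l<j$. For $\varphi\in K$, the difference $D^j(\varphi Q)-\varphi D^jQ$ is a $K$-linear combination of the $D^lQ$ with $l<j$. Hence $V_j$ is a $K$-subspace and the map
$$
V_j\to W^{\rho'},\qquad Q\mapsto(\ell_i(D^jQ)\bmod I)_i,
$$
is $K$-linear, with kernel $V_{j+1}$. By \eqref{eq:folner}, the codimension of $V_\nu$ in $V$ is at most
$$
2^{N-1}\nu\delta^2\rho\binom{s+N-2}{N-2}\leq\frac{s^2}{N^2}\,\rho\binom{s+N-2}{N-2}<\rho\binom{s+N}{N}.
$$
Thus $V_\nu\neq0$.
\end{proof}

\subsection{Zeros and Poles}
Take $Q$ as in Lemma~\ref{lem:aux} and put $Q_0=GQ\notin\fp$. Write $\ell_i(D^jQ)=A_{ij}F_1+B_{ij}F_2$. Let $S$ be a finite set of places such that, for $v\notin S$, the function $t-t(v)$ is a uniformizer and the coefficients of $Q,G,A_{ij},B_{ij}$ are regular.

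Let $P$ be a zero of $\fp$ with $Q_0(P)\neq0$. Consider a common zero $v\notin S$ of $F_1(P)$ and $F_2(P)$ at which $P$ is regular and $G(P)$ does not vanish. The $m_i(P)$ are regular at $v$, and \eqref{eq:reduction} gives
$$
G(P)\,D^j(Q(P))=\sum_i\big(A_{ij}(P)F_1(P)+B_{ij}(P)F_2(P)\big)\,m_i(P),\qquad j<\nu.
$$
So $D^j(Q(P))$ vanishes at $v$ for all $j<\nu$. In characteristic zero, this means that $\ord_vQ(P)\geq\nu$. The number of these places is therefore at most $h(Q(P))/\nu$.

Let $h_v\geq0$ be the largest pole order at $v$ of a coordinate of $P$, so that $\sum h_v=h(P)$. For $v\notin S$ and $j\geq1$, the pole order of $D^jP_i$ is zero if $h_v=0$, and at most $h_v+j\leq2jh_v$ otherwise. For $v\in S$ it is at most $h_v+O(1)$. Hence
$$
h(Q(P))\leq(s+2w)\,h(P)+O(1).
$$
The remaining common zeros lie in $S$, among the poles of $P$, or among the zeros of $G(P)$. There are at most $(1+c)h(P)+O(1)$ of them. Since $s/\nu\leq\varepsilon\delta+c+1$, Proposition~\ref{prop:key} holds with $C=2w+2c+2$.\qed

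\section{Orbits of Polarized Endomorphisms}
In this section we prove Theorem~\ref{th:polarized}. We keep its notation and write $x_n=f^n(x)$.

\subsection{The General Estimate}
\begin{proposition}\label{prop:orbit}
For any $\varepsilon>0$, the set $\{n;\;r_Y(x_n)>\varepsilon q^n\}$ is negligible.
\end{proposition}
\begin{proof}
We may assume that $Y\neq\emptyset$, so that $N=\dim X\geq2$. After replacing $L$ by a power, there are a finite morphism $\pi:X\to\PP^N$ with $\pi^*\mathcal O(1)\simeq L$ and two sections of $L$ whose common zero set contains $Y$ and has codimension two. We use the height $h\circ\pi$ on $X$. When $\pi(x_n)$ is not at infinity, we denote it by $P_n\in K^N$.

Consider the progressions of Lemma~\ref{lem:classes}. Each set $\{x_n;\;n\in\mathcal P_i\}$ is Zariski dense, because finitely many of its images under iterates of $f$ cover a tail of the orbit. Let $\fp_i$ be the ideal of differential polynomials vanishing at all the $P_n$ with $n\in\mathcal P_i$. Then $\fp_i\cap R=0$. If $Q_0\notin\fp_i$, Lemma~\ref{lem:classes} shows that $P_n$ is defined and $Q_0(P_n)\neq0$ for all $n\in\mathcal P_i$ outside a negligible set. In particular $\fp_i$ is prime. Take $\varepsilon'>0$ and let $C$ be the largest of the constants $C(\fp_i,\varepsilon')$ in Proposition~\ref{prop:key}.

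Now fix $j\geq0$ and let $\sigma_1,\sigma_2\in H^0(X,L^{q^j})$ be the pull-backs of our two sections by $f^j$. Their common zero set has codimension two, since $f$ is finite. The norm under $\pi$ of a nonzero section $\sigma$ of $L^{q^j}$ is a form of degree $\delta=q^j\deg\pi$, whose zero set is $\pi(\{\sigma=0\})$. Let $F_1$ be the norm of $\sigma_1$. Each component of codimension one of $\pi^{-1}(\{F_1=0\})$ lies in $\{\sigma_2+u\sigma_1=0\}$ for at most one $u\in K$. Choosing a different $u$, the norm $F_2$ of $\sigma_2+u\sigma_1$ is coprime to $F_1$. Both forms vanish on $\pi(f^{-j}(Y))$.

This inclusion persists on the fibers of a model over a dense open subset of $B$. So, outside a finite set of places depending on $j$, if $x_n$ reduces into $Y$ at $v$, then $v$ is a pole of $P_{n-j}$ or a common zero of $F_1(1,P_{n-j})$ and $F_2(1,P_{n-j})$. By Proposition~\ref{prop:key} and \eqref{eq:canonical}, for $n$ outside a negligible set we have
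\begin{align*}
r_Y(x_n)&\leq(\varepsilon'q^j\deg\pi+C+1)\,h(P_{n-j})+O(1)\\
&=\big(\varepsilon'\deg\pi+(C+1)q^{-j}\big)\,\hat h_f(x)\,q^n+O(1).
\end{align*}
The constant $C$ is independent of $j$. We choose first $\varepsilon'$ and then $j$ so that the coefficient of $q^n$ is smaller than $\varepsilon$.
\end{proof}

\subsection{Preperiodic Targets}
The differential Mordell--Lang property is easy to check when the orbit reduces to an \'etale cycle at some place.

\begin{lemma}\label{lem:formal}
Let $k'$ be a field of characteristic zero and $z=(z_1,\ldots,z_N)$. Consider $F\in k'[[s,z]]^N$ with $F(0,0)=0$ and $\det\partial_zF(0,0)\neq0$. Take $u_0\in(sk'[[s]])^N$ and put $u_{n+1}=F(s,u_n)$. There is $m\geq1$ with the following property. Let $\varphi_1,\ldots,\varphi_r\in k'[[s,z]]$ and let $Q$ be a differential polynomial over $k'((s))$, with derivation $d/ds$. If
$$
Q(\varphi_1(s,u_n),\ldots,\varphi_r(s,u_n))=0
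$$
for infinitely many $n$ in a class modulo $m$, then this holds for all $n\geq0$ in the class.
\end{lemma}
\begin{proof}
Let $\Gamma$ be the multiplicative group generated by the eigenvalues of $\partial_zF(0,0)$ and let $m$ be the order of its torsion subgroup. The automorphism $\varphi\mapsto\varphi(s,F(s,z))$ acts on each finite dimensional space $k'[[s,z]]/(s,z)^j$ with eigenvalues in $\Gamma$. Hence each coefficient of the series $\varphi(s,u_n)$ is, as a function of $n$, a finite sum $\sum p_\gamma(n)\gamma^n$, with $\gamma\in\Gamma$ and polynomials $p_\gamma$. The same is then true for the coefficients of the series in the statement. By the Skolem--Mahler--Lech theorem \cite{Lech}, on a class modulo $m$ such a sum vanishes identically or has finitely many zeros.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:polarized}]
The first assertion follows from Proposition~\ref{prop:orbit}. For the second one, we may assume that the points of $Y$ are rational. Over a dense open set $B'\subset B$, the variety $X$ has a smooth projective model on which $f$ is a morphism, \'etale along the sections given by the cycles. If no $x_n$ reduces into $Y$ at a point of $B'$, then $r_Y(x_n)$ is bounded. Otherwise, at some $v\in B'$, a tail of the orbit reduces to an \'etale cycle. We apply Lemma~\ref{lem:formal} to the first return map, in formal coordinates at each point of this cycle. It shows that the orbit has the differential Mordell--Lang property, and we conclude by Proposition~\ref{prop:orbit}.
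\end{proof}

\section{Differential Equations along Two Orbits}\label{sec:ML}
For two rational maps there need not be a place where both orbits become preperiodic. We shall reduce also modulo a prime number.

\begin{theorem}\label{th:ML}
Let $f,g\in K(z)$ have degree $d\geq2$, and let $a,b\in\PP^1(K)$ satisfy $\hat h_f(a)>0$ and $\hat h_g(b)>0$. Then the orbit $(x_n,y_n)=(f^n(a),g^n(b))$ has the differential Mordell--Lang property.
\end{theorem}

Fix a Kolchin closed set $Z$ with infinite return set $\mathcal N$. In each chart, $Z$ is given by finitely many differential equations. We may extend $K$, exchange the two factors and conjugate the maps. We may also {\em pass to a subprogression}. This means that we choose a progression containing infinitely many elements of $\mathcal N$, and renumber it by $\ZZ_{\geq0}$. We denote by $F,G$ the corresponding iterates of $f,g$. Our goal is to reach a situation where every index belongs to $\mathcal N$.

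We use $p$-adic normal forms, as in \cite{BGKT}. When one coordinate is indifferent and the other one is attracting, that method alone only shows that the returns are sparse. We treat this case by means of an absolute value with irrational radius, or by a theorem of Ritt when both maps are constant.

\subsection{Choice of a Place and of a Prime}
By Baker's theorem \cite{Baker}, if a rational map has a non-preperiodic point of canonical height zero, then it is conjugate over $\overline K$ to a map in $k(z)$. So we may assume that one of the following holds:
\begin{enumerate}
\item[(I)] Every critical point of $g$ is preperiodic or has positive canonical height.
\item[(II)] Both $f$ and $g$ belong to $k(z)$, and $f$ is not postcritically finite.
\end{enumerate}
Embed into $\CC$ the algebraic closure of the field generated over $\QQ$ by the coefficients of $f$. Choose a periodic point $\gamma$ of $f$ that is repelling for this embedding, with multiplier $\lambda\neq0$. We may assume that $\gamma$ and the critical points of $g$ are $K$-rational.

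The point $\gamma$ is not exceptional. By \eqref{eq:fmt} and Proposition~\ref{prop:roth} in the Appendix, the number of places with $i_v(x_n,\gamma)>0$ tends to infinity with $n$. Hence there is a place $v_0$ where $f$ and $g$ have good reduction, $\lambda$ is a unit, and some $x_n$ reduces to $\gamma$. From now on $t$ is a uniformizer at $v_0$ and $D=d/dt$.

All our data are defined over the fraction field of a finitely generated ring $\Lambda\subset k$. After inverting an element of $\Lambda$, we have the following properties.
\begin{enumerate}
\item[a)] The curve $B$ has a smooth projective model over $\Lambda$ with geometrically connected fibers, and $v_0$ extends to a section with local equation $t$.
\item[b)] The maps $f,g$ are given by forms over $\Lambda[[t]]$ with unit resultants, and $\lambda\in\Lambda[[t]]^*$. The points $a,b,\gamma$ and the critical points of $g$ belong to $\PP^1(\Lambda[[t]])$. The Jacobian form of $g$ is a unit times the product of the linear forms of the critical points, with their multiplicities.
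\item[c)] Over the function field of any closed fiber, the reduction of $b$ has infinite orbit. In case (I), a critical point of $g$ with periodic reduction is periodic.
\end{enumerate}
Only c) needs an explanation. Over any function field, the resultant gives
$$
h(g(z))\geq d\,h(z)-(2d-1)h(g),
$$
where $h(g)$ is the height of the vector of coefficients. So a point of height greater than $(2d-1)h(g)$ has infinite orbit. A point of positive canonical height has such an iterate, and we can preserve finitely many heights in all the fibers. We can also keep distinct the points of the finite critical orbits. This gives c).

By Cassels' theorem \cite{Cassels}, there is an embedding $\Lambda\subset\ZZ_p$ for some prime $p>d$. Put $A=\ZZ_p[[t]]$ and $\fm=(p,t)$. Both orbits are eventually periodic modulo $\fm$. Pass to a subprogression, replace $\gamma$ by the appropriate point of its cycle, and change coordinates by matrices that are invertible over $A$, and constant in case (II). We obtain $\gamma=0$, $F,G\in A[[z]]$ and
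$$
F(0)=0,\qquad x_0,\,y_0,\,G(0)\in\fm,\qquad F'(0)\equiv1,\quad G'(0)\equiv0\text{ or }1\pmod\fm.
$$

If $G'(0)\in\fm$, then $G$ has a unique fixed point $y_*\in\fm$. In this situation we write
$$
G(y_*+\eta)=y_*+\kappa\eta^e+\cdots,\qquad\kappa\in A\setminus\{0\},\qquad\eta_n=y_n-y_*.
$$
Note that $\eta_0$ divides every $\eta_n$ in $A$, and that $\eta_0\in\fm\setminus pA$ by c). The integer $e$ is a product of local degrees of $g$, so it is prime to $p$. Passing to a subprogression, we assume that $e\equiv1\pmod p$. There are three cases:
\begin{enumerate}
\item $G'(0)\equiv1\pmod\fm$.
\item $G'(0)\in\fm$, and either $e\geq2$, or $e=1$ and $\kappa\in\fm\setminus pA$.
\item $G'(0)\in\fm$, $e=1$ and $\kappa\in pA$.
\end{enumerate}

\begin{lemma}\label{lem:three}
Case (3) does not occur under hypothesis (I).
\end{lemma}
\begin{proof}
In case (3), the reduction of $y_*$ modulo $p$ is periodic with multiplier zero. By b), its cycle contains the reduction of a critical point of $g$. By c), this critical point is periodic. Its cycle contains a point $y'\in y_*+pA$. Since $\kappa\in pA$, the $G$-orbit of $y'$ converges $p$-adically to $y_*$. Hence $y'=y_*$, and $y_*$ is a critical point of $G$. This contradicts $e=1$.
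\end{proof}

\subsection{Normal Forms}
Let $\KK$ be a complete valued extension of $\QQ_p$ with dense value group. We use brackets $\langle\ \rangle$ for the rings of power series converging on closed polydiscs.

\begin{lemma}\label{lem:flow}
Let $F\in\KK[[z]]$ have integral coefficients, with $|F(0)|<1$ and $|F'(0)-1|<1$, and let $|z_0|<1$. There are an $F$-stable disc $|z|\leq r<1$ containing $z_0$, an integer $m\geq1$ and $\Theta\in\KK\langle z/r,n\rangle$ such that $F^{mn}(z)=\Theta(z,n)$ for all $n\geq0$.
\end{lemma}
\begin{proof}
Take $r\in|\KK^*|$ with $|F(0)|,|z_0|<r<1$. The operator $\Delta\varphi=\varphi\circ F-\varphi$ on $\KK\langle z/r\rangle$ has norm smaller than one, so $(1+\Delta)^{p^i}\to1$. After rescaling the disc, some iterate of $F$ is thus congruent to the identity modulo $p$. As $p$ is odd, the iterates of such a map are interpolated by a convergent power series, by Poonen's theorem \cite{Poonen}.
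\end{proof}

\begin{lemma}\label{lem:attracting}
Let $H(\eta)=\kappa\eta^eU(\eta)$ be a convergent series over $\KK$, with $U(0)=1$, $\kappa\neq0$ and $p\nmid e$. If $e=1$, assume that $|\kappa|<1$. There is an analytic isometric automorphism $\phi$ of a small disc $|\eta|\leq r$, fixing $0$, such that $\phi\circ H=\kappa\,\phi^e$.
\end{lemma}
\begin{proof}
This is the usual Koenigs or B\"ottcher coordinate. Put
$$
\phi(\eta)=\eta\prod_{n\geq0}U(H^n(\eta))^{1/e^{n+1}}.
$$
The exponents lie in $\ZZ_p$, and $H$ is a contraction on a small disc. Hence the product converges there to a series at distance less than one from $1$. The functional equation follows by shifting the index.
\end{proof}

\subsection{An Absolute Value with Irrational Radius}
Let us prove Theorem~\ref{th:ML} in cases (1) and (2). Take $0<\tau<1$ with $\tau\notin p^{\QQ}$, and let $\KK$ be the completion of the fraction field of $A$ for the absolute value
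$$
\Big|\sum a_it^i\Big|=\max_i|a_i|_p\,\tau^i.
$$
The derivation $D$ extends to $\KK$, with $|D\varphi|\leq|\varphi|/\tau$. For $\varphi\in\KK^*$ there is a unique integer $\omega(\varphi)$ such that $|\varphi|\in p^{\ZZ}\tau^{\omega(\varphi)}$. The homomorphism $\omega$ vanishes on $\QQ_p^*$ and is nonnegative on $A\setminus\{0\}$. For a given $\varphi\in\fm\setminus pA$, we have $\omega(\varphi)\geq1$ when $\tau$ is close to $1$. In case (2), we choose $\tau$ so that
\begin{equation}\label{eq:omega}
\omega(\eta_0)\geq1,\qquad\text{and}\quad\omega(\kappa)\geq1\ \text{ if }e=1.
\end{equation}
These inequalities are preserved on passing to a subprogression.

By Lemma~\ref{lem:flow}, we may assume that $x_n$ is the value at $n$ of a series in $\KK\langle n\rangle$. Applying $D$ to its coefficients, the same is true for every $D^jx_n$. Let $Q$ be one of the equations of $Z$.

In case (1), Lemma~\ref{lem:flow} also applies to $G$. Then $Q(x_n,y_n)$ is the value of a series in $\KK\langle n\rangle$ with infinitely many zeros in $\ZZ_p$. This series is zero, as required.

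In case (2), we have $\eta_n\to0$. After discarding some initial terms, Lemma~\ref{lem:attracting} gives $\Psi\in\KK\langle w/r\rangle$ and $w_n\in\KK^*$ such that
$$
y_n=y_*+\Psi(w_n),\qquad w_{n+1}=\kappa w_n^e,\qquad|w_n|=|\eta_n|.
$$
By \eqref{eq:omega}, the integers $\omega(w_n)$ are strictly increasing. The logarithmic derivatives $\ell_n=Dw_n/w_n$ satisfy $\ell_{n+1}=D\kappa/\kappa+e\ell_n$. So $\ell_n$ is an affine function of $n$ or of $e^n$, and it is the value at $n$ of a series $\ell\in\KK\langle n\rangle$. The ring $\KK\langle n,w/r\rangle$ is stable under the operator $D+\ell\,w\,\partial/\partial w$, where $D$ acts on the coefficients. We conclude that
$$
Q(x_n,y_n)=H(n,w_n),\qquad H\in\KK\langle n,w/r\rangle.
$$

Suppose that $H\neq0$. Take an infinite sequence in $\mathcal N$ converging to some $n_\infty\in\ZZ_p$, with terms different from $n_\infty$, and expand
$$
H=\sum_{i,l}h_{il}\,(n-n_\infty)^iw^l.
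$$
The support of this series has finitely many minimal elements for the product order, and the numbers $|h_{il}|r^l$ are bounded. So, far enough along the sequence, every non-minimal term is strictly smaller than some minimal term. Since the sum is zero, two distinct minimal terms have the same absolute value. One pair $(i,l)\neq(i',l')$ occurs infinitely often. We have $l\neq l'$, because $|n-n_\infty|\to0$. As $\omega(n-n_\infty)=0$, we obtain
$$
(l-l')\,\omega(w_n)=\omega(h_{i'l'})-\omega(h_{il})
$$
for infinitely many $n$. This is impossible. Hence $H=0$, and $Q(x_n,y_n)=0$ for all $n$.

\subsection{Maps with Constant Coefficients}
It remains to treat case (3). By Lemma~\ref{lem:three}, hypothesis (II) holds. Thus $F,G\in\ZZ_p[[z]]$ and $y_*,\kappa\in p\ZZ_p$.

By Weierstrass preparation, $\eta_0$ has a zero $t_1\in\CC_p$ with $|t_1|<1$. We expand the elements of $A$ in powers of $s=t-t_1$. Since $x_0$ is not constant, we have
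$$
x_0=z_1+\sigma,\qquad z_1\in\CC_p,\quad|z_1|<1,\quad0\neq\sigma\in s\,\CC_p[[s]].
$$
By Lemma~\ref{lem:flow} over $\CC_p$, we may assume that $F^n(z)=\Theta(z,n)$ on a closed disc centered at $0$ and containing $z_1$. Put $\xi(z)=\partial_n\Theta(z,0)$. Differentiating the identity $\Theta(\Theta(z,n),n')=\Theta(z,n+n')$, we get
\begin{equation}\label{eq:flow}
\partial_n\Theta(z,n)=\xi(z)\,\partial_z\Theta(z,n)=\xi(\Theta(z,n)).
\end{equation}
If $\xi(z_1)=0$, then $(z_1,y_*)$ is a fixed point of $(F,G)$ with nonzero multipliers, and we conclude by Lemma~\ref{lem:formal}. So we assume that $\xi(z_1)\neq0$. Let $\mathcal K$ be the fraction field of $\CC_p\langle n\rangle$ and write
$$
\Theta(z_1+\zeta,n)=\sum_{i\geq0}\theta_i\zeta^i,\qquad\theta_i\in\CC_p\langle n\rangle.
$$

\begin{lemma}\label{lem:ritt}
The elements $\theta_i\in\mathcal K$ are algebraically independent over $\CC_p$.
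\end{lemma}
\begin{proof}
Let $\mu=F'(0)$ and let $\Phi(u)=u+\cdots$ be the Poincar\'e series, defined by $F(\Phi(u))=\Phi(\mu u)$. For our complex embedding, the fixed point $0$ is repelling. Ritt's theorem \cite{Ritt,BB} says that if the Poincar\'e function at a repelling fixed point satisfies an algebraic differential equation, then the map is conjugate to a power map, to a Chebyshev polynomial up to sign, or to a Latt\`es map. These maps are postcritically finite and $F$ is not. So $\Phi$ satisfies no such equation over $\CC$. By linear algebra, it satisfies none over $\CC_p$ either.

By \eqref{eq:flow}, the nonzero vector field $\xi\,\partial_z$ is invariant under $F$. Its pull-back by $\Phi$ is invariant under $u\mapsto\mu u$, and $\mu$ is not a root of unity. Hence $\xi(\Phi)=c\,u\,\Phi'$, with $c\in\CC_p^*$. The field generated over $\CC_p$ by $u$, $\Phi$ and all the $\xi^{(i)}(\Phi)$ is therefore stable under $d/du$, so it has infinite transcendence degree. It follows that $z,\xi,\xi',\ldots$ are algebraically independent. The function $\theta_0$ is not constant, as its derivative at $n=0$ is $\xi(z_1)$. Thus $\theta_0,\xi(\theta_0),\xi'(\theta_0),\ldots$ are algebraically independent too.

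Finally, compare the coefficients of $\zeta^i$ in \eqref{eq:flow}. We find that $\theta_1=\xi(\theta_0)/\xi(z_1)\neq0$ and, by induction, that $\xi^{(i)}(\theta_0)\in\CC_p(\theta_1,\ldots,\theta_{i+1})$. So $\CC_p(\theta_0,\ldots,\theta_{i+1})$ has transcendence degree $i+2$.
\end{proof}

Let $\Psi$ be the formal series linearizing $G$ at $y_*$. Since $\eta_0\in s\,\CC_p[[s]]$, we can define
$$
\mathbf x=\sum_i\theta_i\sigma^i\in\CC_p\langle n\rangle[[s]],\qquad
\mathbf y(w)=y_*+\Psi\big(w\,\Psi^{-1}(\eta_0)\big)\in\CC_p[w][[s]].
$$
The value of $\mathbf x$ at $n$ is $x_n$, and $\mathbf y(\kappa^n)=y_n$. Let $Q$ be an equation of $Z$. The coefficients of the Laurent series $Q(\mathbf x,\mathbf y(w))$ generate an ideal $J\subset\CC_p\langle n\rangle[w]$, which vanishes at $(n,\kappa^n)$ for $n\in\mathcal N$. We have to show that $J=0$.

Suppose not, and let $H$ be the monic generator of $J\mathcal K[w]$. Then $\varphi H\in J$ for some nonzero $\varphi\in\CC_p\langle n\rangle$. The series $\varphi$ has finitely many zeros in $\ZZ_p$ and the numbers $\kappa^n$ are distinct. Hence $H\notin\CC_p[w]$, and $H$ has a root $w_*\in\overline{\mathcal K}$ that is transcendental over $\CC_p$. The differential polynomial
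$$
\widetilde Q(X)=Q(X,\mathbf y(w_*)),
$$
with coefficients in $\CC_p(w_*)((s))$, vanishes at $\mathbf x$.

By Lemma~\ref{lem:ritt}, there is $i_0$ such that the $\theta_i$ with $i\geq i_0$ are algebraically independent over $\CC_p(w_*,\theta_0,\ldots,\theta_{i_0-1})$. We may then replace them by arbitrary constants in the identity $\widetilde Q(\mathbf x)=0$. If $\widetilde Q$ has order at most $r$, we obtain
$$
\widetilde Q\Big(\sum_{i<i_0}\theta_i\sigma^i+\sum_{i=0}^rc_i\sigma^{i_0+i}\Big)=0,\qquad c_0,\ldots,c_r\in\QQ.
$$
The Wronskian of $\sigma^{i_0},\ldots,\sigma^{i_0+r}$ is nonzero, so this forces $\widetilde Q=0$. As $w_*$ is transcendental, $Q(X,\mathbf y(w))$ is identically zero. This contradicts $J\neq0$, and Theorem~\ref{th:ML} is proved.\qed

\section{The Greatest Common Divisor of Two Orbits}
We now combine the previous results.

\begin{proof}[Proof of Theorem~\ref{th:gcd}]
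Put $x_n=f^n(a)$ and $y_n=g^n(b)$. By density, neither $a$ nor $b$ is preperiodic, so $x_n\neq\alpha$ and $y_n\neq\beta$ for large $n$. If one of the two canonical heights is zero, the sum in the statement is bounded, by \eqref{eq:fmt}. Assume that both are positive and, by symmetry, that $\alpha$ is not exceptional.

The endomorphism $(f,g)$ of $\PP^1\times\PP^1$ is polarized of weight $d$. Take $Y=\{(\alpha,\beta)\}$ and the model $B\times\PP^1\times\PP^1$. By Theorem~\ref{th:ML} and Proposition~\ref{prop:orbit}, we have
$$
r_Y(x_n,y_n)=o(d^n).
$$
Given $\varepsilon>0$, choose $M$ as in Proposition~\ref{prop:roth}. Writing $u^+=\max\{u,0\}$, we obtain
\begin{align*}
\sum_v\min\{i_v(x_n,\alpha),i_v(y_n,\beta)\}&\leq M\,r_Y(x_n,y_n)+\sum_v(i_v(x_n,\alpha)-M)^+\\
&\leq\varepsilon d^n+o(d^n).
\end{align*}
Since $\varepsilon$ is arbitrary, the theorem follows.
\end{proof}

\begin{example}\label{ex:sharp}
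Let $K=\CC(t)$ and $f=g=z^2$. For $a=b=t$ and $\alpha=\beta=1$, the orbit lies on the diagonal and the greatest common divisor has degree $2^n$. For $a=t$, $b=t(t+1)$ and $\alpha=\beta=0$, the orbit is Zariski dense, both targets are exceptional, and the greatest common divisor is $t^{2^n}$. The second case also shows that multiplicities cannot be included in the first assertion of Theorem~\ref{th:polarized} without a hypothesis on $Y$.
\end{example}

\appendix
\section{Contacts of Large Multiplicity}
This Appendix is independent of Sections 3 to 6. It combines Silverman's pull-back argument \cite{Si93} with the Wronskian method of Osgood and Steinmetz, used by Wang for function fields (see \cite{Steinmetz,Wang}). We include the proofs because we need a sum over all the places.

\begin{lemma}\label{lem:wronskian}
Given $\gamma_1,\ldots,\gamma_r\in K$, there is an integer $M_0$ such that
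$$
\sum_v\big(\max_l\ord_v(z-\gamma_l)-M_0\big)^+\leq3h(z)+O(1),\qquad z\in K\setminus\{\gamma_1,\ldots,\gamma_r\}.
$$
\end{lemma}
\begin{proof}
Let $U_s$ be the $k$-span of the monomials of degree at most $s$ in the $\gamma_l$. Its dimension grows at most polynomially, so we can choose $s$ such that $u=\dim U_s$ and $u'=\dim U_{s+1}$ satisfy $u'\leq2u$. Extend a basis $b_1,\ldots,b_u$ of $U_s$ to a basis $b_1,\ldots,b_{u'}$ of $U_{s+1}$, and consider the Wronskian
$$
W=W(b_1,\ldots,b_{u'},zb_1,\ldots,zb_u).
$$
If $W=0$, then $z$ is a quotient of elements of $U_{s+1}$. Its height is bounded and the inequality is clear. Assume that $W\neq0$ and put $m_v=(\max_l\ord_v(z-\gamma_l))^+$.

The Wronskian does not change if we replace $z$ by $z-\gamma_l$. Suppose that $t-t(v)$ is a uniformizer and that the $\gamma_l$ are regular at $v$. If $z$ is regular at $v$, the last $u$ columns give $\ord_vW\geq u(m_v-3u)^+$. If $z$ has a pole of order $h_v>0$, then $m_v=0$, and the identity
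$$
W=z^{u+u'}\,W(b_1/z,\ldots,b_{u'}/z,b_1,\ldots,b_u)
$$
gives $\ord_vW\geq-3uh_v$. At the finitely many other places, a direct estimate of the columns gives $\ord_vW\geq um_v-uh_v-O(1)$, where $h_v=(-\ord_vz)^+$. Since $\sum_v\ord_vW=0$, the lemma holds with $M_0=3u$.
\end{proof}

\begin{proposition}\label{prop:roth}
Let $f\in K(z)$ have degree $d\geq2$. Assume that $a\in\PP^1(K)$ is not preperiodic and that $\alpha\in\PP^1(K)$ is not exceptional. For any $\varepsilon>0$ there is $M$ such that, for all large $n$,
$$
\sum_v\big(i_v(f^n(a),\alpha)-M\big)^+\leq\varepsilon d^n.
$$
\end{proposition}
\begin{proof}
Let $e_j$ be the largest local degree of $f^j$ at a preimage of $\alpha$. At most two points are totally ramified for $f$. If three consecutive points of an orbit leading to $\alpha$ were totally ramified, two of them would coincide. Then $\alpha$ would belong to a totally ramified cycle, and it would be exceptional. Hence
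$$
e_j\leq d^j(1-1/d)^{\lfloor j/3\rfloor}.
$$
Fix $j$ such that $3e_jd^{-j}\hat h_f(a)<\varepsilon$.

A finite extension of $K$ multiplies heights by its degree, and it multiplies the sum in the statement by at least its degree. So we may assume that the distinct points $\gamma_1,\ldots,\gamma_r$ of $f^{-j}(\alpha)$ are rational. After a constant change of coordinate, they are finite. Outside a finite set of places, $f^j$ has good reduction and the $\gamma_l$ are regular with distinct values. Thus
$$
i_v(f^j(z),\alpha)\leq e_j\big(\max_l\ord_v(z-\gamma_l)\big)^++c_v,
$$
where the constants $c_v$ do not depend on $z$ and almost all of them are zero. Apply Lemma~\ref{lem:wronskian} to $z=f^{n-j}(a)$ and put $M=e_jM_0$. By \eqref{eq:canonical}, the sum in the statement is at most $3e_jd^{-j}\hat h_f(a)\,d^n+O(1)$.
\end{proof}

\end{document}
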